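# Contact divisors of symplectic singularities

Claude

*Autonomous unpublished manuscript*

## Introduction

Symplectic singularities were introduced by Beauville in [B], where he proves that an isolated one with smooth projective tangent cone is the closure of a minimal nilpotent orbit. His proof turns on a single number. In dimension $2r$ the exceptional divisor has discrepancy at least $r-1$; once equality is established, the symplectic form induces a contact structure on that divisor. The paper ends by asking whether isolated symplectic singularities can be classified.

We now know that their local fundamental group is finite [Br], but that those for which it is trivial already form infinite families in each even dimension $\ge 4$ ([BBFJLS], [N3]; see also [BGM]). All symplectic singularities are cones [XZ], and even hyperkähler cones ([NO], [O]). Two classes have been classified: the isolated singularities with a projective symplectic resolution [LL], and the cones over Fano contact manifolds ([OA], [HLW]). We show here that Beauville's equality survives without any hypothesis, and that it leads to a finiteness theorem for all isolated symplectic singularities.

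Call a divisor over the singular point a *contact divisor* if its discrepancy is $r-1$, and let $\nu$ be the number of these divisors. For a rational double point, $\nu$ is the Milnor number. A small loop around a divisor defines a conjugacy class in the local fundamental group, which we call the class of the divisor.

**Theorem.** *Let $(V,\mathrm o)$ be an isolated symplectic singularity of dimension $2r$, with local fundamental group $\pi$.*

a) *Every nontrivial conjugacy class of $\pi$ is the class of a contact divisor.*

b) *The trivial class is the class of a contact divisor if and only if $(V,\mathrm o)$ is not a quotient singularity.*

c) *For given $r$ and $n$ there are, up to analytic isomorphism, only finitely many $(V,\mathrm o)$ with $\nu\le n$.*

Thus $\nu$ is at least the number of nontrivial conjugacy classes of $\pi$. Equality characterizes the quotient singularities, for which it is the McKay correspondence ([IR], [K1]). In particular $\nu=0$ only at a smooth point. Since $\nu$ is at most the number of components of the exceptional locus of any resolution, *in each dimension only finitely many isolated symplectic singularities admit a resolution with a given number of exceptional components*.

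The proof rests on Odaka's theorem [O]. On a cone, discrepancies are computed by the closed orbits of the circle action, an idea due to McLean [M] and Li–Zhou [LZ]. The latter obtain the upper bound $2r-1$ for the minimal discrepancy by bend and break. To reach $r-1$, we attach to a shortest orbit a curve $\mathbf C^*\to V$, built from the twistor line, on which the Liouville form has a nonzero period. If the discrepancy were too large this curve would move with its ends fixed, and its period would tend to $0$ at every point at infinity of the family. This contradicts the maximum principle. The estimate used here is a relative of the cancellation at nodal conics in [OA] and [HLW] (see also [F]). Part c) is then reduced to Namikawa's finiteness theorem [N2], which assumes a bound on the degrees of the generators.

In §5 we deduce the minimal discrepancy of an arbitrary symplectic variety along its singular locus, and discuss the case $\nu=1$. We do not obtain the explicit list of the singularities with a given $\nu$.

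## 1. Definition and basic properties

(1.1) We work over $\mathbf C$, and write $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t)$. Until §5, $(V,\mathrm o)$ is an isolated symplectic singularity of dimension $2r$ in the sense of [B], with symplectic form $\varphi$; we allow $\mathrm o$ to be a smooth point. Such a singularity is rational Gorenstein. Resolutions $f:X\to V$ are assumed to be isomorphisms outside $\mathrm o$.

A *divisor over* $\mathrm o$ is a prime divisor $E\subset f^{-1}(\mathrm o)$ in some resolution, considered as a valuation. Its *discrepancy* $k(E)$ is the order of $f^*\varphi^r$ along $E$. Its *class* $[E]$ is the conjugacy class in $\pi$ of a small positive loop around $E$. These notions depend only on the analytic germ $(V,\mathrm o)$.

**Definition 1.2.** *A contact divisor is a divisor $E$ over $\mathrm o$ with $k(E)=r-1$. The number of contact divisors is denoted by $\nu$.*

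(1.3) Odaka's theorem ([O], Cor. 1.3) says that $(V,\mathrm o)$ is analytically isomorphic to the vertex of an affine variety whose smooth locus carries a hyperkähler cone metric $d\rho^2+\rho^2g_S$. The complex structure $I$ is the given one, and the Euler field $\xi=\rho\,\partial/\partial\rho$ comes from an algebraic torus action and has positive weights. We replace $V$ by this variety, and put $U=V\smallsetminus\{\mathrm o\}$.

Since the singularity is isolated, $S$ is a compact 3-Sasakian manifold ([BG], ch. 13). It has positive Ricci curvature, so $\pi=\pi_1(U)$ is finite. The fields $\xi,I\xi,J\xi,K\xi$ integrate to an action on $U$ of the group $\mathbf H^*$ of nonzero quaternions. The subgroup $\mathbf C^*$ acts algebraically, so that
$$V=\operatorname{Spec}R,\qquad R=\bigoplus_{d\ge0}R_d,\qquad R_0=\mathbf C .$$
Its stabilizers on $U$ are finite, of bounded order.

We take for $\varphi$ the form $\omega_J+\sqrt{-1}\,\omega_K$, which has weight $2$, and put $\theta=i_\xi\varphi$. Then $d\theta=2\varphi$. Since $\theta(\xi)=0$, for any holomorphic map $g$ to $U$ and any invertible function $\lambda$ we have
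$$(\lambda\cdot g)^*\theta=\lambda^2\,g^*\theta. \tag{1}$$

(1.4) A *sector* is a pair $\sigma=(t,F)$, where $t$ is a positive rational number and $F$ is a connected component of the fixed locus of $\zeta=\mathbf e(t)$ in $U$. Only finitely many sectors have $t$ below a given bound. Choose $x\in F$. The *class* $[\sigma]$ is the conjugacy class of the loop $\tau\mapsto\mathbf e(\tau)x$, $0\le\tau\le t$.

Write the eigenvalues of $d\zeta$ on $T_xU$ as $\mathbf e(-\alpha_1),\dots,\mathbf e(-\alpha_{2r})$, with $0\le\alpha_j<1$, and put
$$a(\sigma)=2rt+\sum_j\alpha_j .$$
The automorphism $M=\zeta^{-1}d\zeta$ of $T_xU$ is symplectic. Its eigenvalues are the $\mathbf e(-\beta_j)$, with $\beta_j=t+\alpha_j$. We can therefore group the indices into $r$ pairs $\{j,j'\}$ with $\beta_j+\beta_{j'}\in\mathbf Z$. We denote by $\|\beta\|$ the distance from $\beta$ to $\mathbf Z$.

**Lemma 1.5.** *The number of pairs $(j,\beta)$ with $\beta\equiv\beta_j \pmod{\mathbf Z}$ and $|\beta|<t$ is $2(a(\sigma)-r)$. In particular $a(\sigma)\ge r$, with equality if and only if $\|\beta_j\|\ge t$ for all $j$.*

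*Proof*: Put $n_j=\beta_j+\beta_{j'}$, a positive integer. For $l\in\mathbf Z$, the inequality $|\beta_j-l|<t$ reads $\alpha_j<l<n_j-\alpha_{j'}$, that is $1\le l\le n_j-1$. Summing over $j$ gives $\sum_j(n_j-1)=2a(\sigma)-2r$. ∎

**Proposition 1.6.** *To each divisor $E$ over $\mathrm o$ is attached a sector $\sigma(E)$ such that*
$$[\sigma(E)]=[E],\qquad k(E)+1\ge a(\sigma(E))\ge r .$$
*The map $E\mapsto\sigma(E)$ is a bijection from the contact divisors onto the sectors with $a(\sigma)=r$.*

*Proof*: We first describe a chart along a sector $(t,F)$. Let $x\in F$. Choose a homogeneous $P\in R$ of positive degree with $P(x)=1$, and let $\Sigma$ be the component of $\{P=1\}$ through $x$. It is smooth and stable under $\zeta$, and the map $(\lambda,y)\mapsto\lambda y$ from $\mathbf C^*\times\Sigma$ to $U$ is étale. We may assume that $\alpha_1=0$ corresponds to $\xi$. Choose regular functions $y_2,\dots,y_{2r}$ on $\Sigma$, forming local coordinates at $x$, with $y_j\circ\zeta=\mathbf e(-\alpha_j)\,y_j$. Up to a unit at $(0,x)$, the pull back of $\varphi^r$ to $\mathbf C\times\Sigma$ is
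$$\lambda^{2r}\Big(\prod_{\alpha_j>0}y_j\Big)\,\Omega ,$$
where $\Omega$ generates the top forms with logarithmic poles along $\lambda\prod_{\alpha_j>0}y_j=0$.

For a valuation $v=c\operatorname{ord}_E$ and a top form $\eta$, put $A_v(\eta)=c\,(\operatorname{ord}_E\eta+1)$. By the Hurwitz formula this does not change when $v$ is extended to a finite extension of the function field. If the center of $v$ in $\mathbf C\times\Sigma$ contains $(0,x)$, we get
$$A_v(\varphi^r)=2r\,v(\lambda)+\sum_{\alpha_j>0}v(y_j)+A_v(\Omega). \tag{2}$$
Moreover $A_v(\Omega)\ge0$, with equality if and only if $v$ is monomial in $\lambda$ and the $y_j$ with $\alpha_j>0$ ([JM], §5).

Now let $E$ be a divisor over $\mathrm o$. Let $t=p/q$ be the minimum of $\operatorname{ord}_E(Q)/\deg Q$ over a set of homogeneous generators $Q$ of $R$. At a general point of $E$ take coordinates $(u,z)$ such that $E$ is given by $u=0$. Then
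$$f(u,z)=u^t\cdot g(u^{1/q},z),$$
where $g$ is holomorphic with values in $U$. Since $f$ is single-valued, $g(\mathbf e(1/q)w,z)=\zeta^{-1}g(w,z)$. Thus $g(0,z)$ lies in a component $F$ of the fixed locus of $\zeta$. This component depends only on $E$, since $E$ is irreducible, and we put $\sigma(E)=(t,F)$. Letting $\delta$ tend to $0$ in the loops $\tau\mapsto\mathbf e(t\tau)\,g(\delta\,\mathbf e(\tau/q),z)$ gives $[E]=[\sigma(E)]$.

Use the chart at $x=g(0,0)$. We have $f=\lambda y$, where $\lambda$ is $u^t$ times a unit and $y_j\in u^{\alpha_j}\mathbf C\{u,z\}$. The order in $u$ is therefore an extension $v$ of $\operatorname{ord}_E$ with $v(\lambda)=t$ and $v(y_j)\ge\alpha_j$. Now (2) gives $k(E)+1\ge a(\sigma(E))$.

If $E$ is a contact divisor, then $a(\sigma(E))=r$, and (2) forces $v$ to be the monomial valuation with weights $t$ and $\alpha_j$. In particular $E$ dominates $F/\mathbf C^*$. Two contact divisors with the same sector can thus be read in the same chart, and so they coincide.

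Conversely, let $a(\sigma)=r$, and let $v$ be this monomial valuation. Its restriction to $\mathbf C(V)$ is $c\operatorname{ord}_E$ for some divisor $E$ over $\mathrm o$. Functions on $V$ are invariant under $(\lambda,y)\mapsto(\zeta\lambda,\zeta^{-1}y)$, which multiplies a monomial of weight $w$ by $\mathbf e(w)$. Hence $c$ is a positive integer. By (2) we have $c\,(k(E)+1)=r$, while $k(E)+1\ge r$. So $c=1$ and $E$ is a contact divisor. Finally $v(Q)\ge t\deg Q$ for all homogeneous $Q$, with equality for $P$, and the center of $v$ on $\operatorname{Proj}R$ is $F/\mathbf C^*$. This gives $\sigma(E)=\sigma$. ∎

*Remark* 1.7. By (1) we have $f^*\theta=u^{2t}g^*\theta$, so $f^*\theta$ is holomorphic and restricts to $0$ on $E$. As in [B], §3, we can then write $f^*\varphi=d(u\tilde\theta)$ locally, and $k(E)=r-1$ means that $\tilde\theta_{|E}$ is a contact form at a general point of $E$. This explains our terminology.

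**Corollary 1.8.** *Let $f:X\to V$ be a resolution. Every contact divisor is a component of $f^{-1}(\mathrm o)$, or is obtained by blowing up the generic point of such a component. In particular $\nu$ is at most the number of these components.*

*Proof*: Let $W$ be a component and $E_W$ the corresponding divisor. Since $X$ is smooth and $\operatorname{div}(f^*\varphi^r)$ is effective, any other divisor $E$ with center contained in $W$ satisfies $k(E)>k(E_W)\ge r-1$. ∎

## 2. Examples

Proposition 1.6 uses only a positive grading for which $\varphi$ has weight $2$, so we may compute with any such grading.

(2.1) *Quotient singularities*

Let $V=\mathbf C^{2r}/G$, where $G\subset \mathrm{Sp}(2r,\mathbf C)$ is finite and acts freely outside $0$. Every isolated symplectic quotient singularity is of this form. A sector is given by a conjugacy class $[g]$ and a number $t>0$ such that $\mathbf e(t)$ is an eigenvalue of $g$. Its class is $[g]$, and $M=g^{-1}$. By Lemma 1.5 we have $a(\sigma)=r$ if and only if $t=\min_j\|\beta_j\|$. So there is exactly one contact divisor in each nontrivial class, and none in the trivial class.

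(2.2) *Minimal orbits*

For $V=\overline{\mathcal O}_{\min}$ the group $\mathbf C^*/\{\pm1\}$ acts freely on $U$. The sectors are the $(l/2,U)$ with $l\ge1$, and they have $a=lr$. Thus $\nu=1$.

(2.3) *Reductions by $\mathbf C^*$*

Let $r\ge2$, and let $b_0,\dots,b_r$ be pairwise coprime positive integers. Let $\mathbf C^*$ act on the quadric $\sum b_iz_iw_i=0$ with weight $b_i$ on $z_i$ and $-b_i$ on $w_i$. The quotient is an isolated symplectic singularity with trivial $\pi$ ([BGM], [N3]). The quotient of the open subset $z\ne0$ is a small modification of it, with exceptional locus $\mathbf P(b_0,\dots,b_r)$ and one point of type $\mathbf C^{2r}/\mu_{b_i}$ for each $i$. The contact divisors are the blow up of the exceptional locus and those lying over these points. Hence $\nu=1+\sum(b_i-1)$.

## 3. Existence of contact divisors

(3.1) We now prove parts a) and b) of the Theorem. In view of Proposition 1.6 we have to produce sectors with $a(\sigma)=r$. They will be the shortest ones in their class.

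**Proposition 3.2.** *Let $\sigma=(t,F)$ be a sector such that $t$ is minimal among the sectors of class $[\sigma]$. If this class is trivial, assume $t<1$. Then $a(\sigma)=r$.*

(3.3) Fix $x\in F$ and put $\bar x=\mathbf jx$, where $\mathbf j$ is the usual unit quaternion. Both points are fixed by $\zeta$. Let us call *hyperbola* a morphism $\gamma:\mathbf C^*\to V$ such that
$$\lim_{s\to\infty}s^{-t}\cdot\gamma(s)=x,\qquad\lim_{s\to0}s^{t}\cdot\gamma(s)=\bar x .$$
Let $P_1,\dots,P_N$ be homogeneous generators of $R$, of degrees $d_1,\dots,d_N$. The condition means that
$$P_i(\gamma(s))=\sum_{|l|\le d_it}c_{il}\,s^l ,$$
where the coefficients of $s^{d_it}$ and $s^{-d_it}$ are $P_i(x)$ and $P_i(\bar x)$; these numbers vanish if $d_it\notin\mathbf Z$. So the hyperbolas form a closed subvariety $\mathcal H$ of the affine space with coordinates $c_{il}$. The set of pairs $(\gamma,s)$ with $\gamma(s)=\mathrm o$ is closed in $\mathcal H\times\mathbf P^1$, so the hyperbolas avoiding $\mathrm o$ form a Zariski open subset $\mathcal H^\circ$. A hyperbola in $\mathcal H^\circ$ maps each circle $|s|=\text{const}$ to a loop of class $[\sigma]$, as one sees by taking the circle large.

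For $\gamma\in\mathcal H$ define the *period*
$$h(\gamma)=\frac1{2\pi\sqrt{-1}}\oint\gamma^*\theta ,$$
where the integral is taken on a circle $|s|=\text{const}$ missing the finite set $\gamma^{-1}(\mathrm o)$. It does not depend on the circle. Indeed, near a point $s_0$ of that set we can write $\gamma=(s-s_0)^\tau\cdot g$, where $\tau>0$ and $g$ is a map to $U$, holomorphic in a root of $s-s_0$. By (1) the residue of $\gamma^*\theta$ at $s_0$ is zero. Since the same circle can be used for all hyperbolas near a given one, $h$ is holomorphic on $\mathcal H$.

**Lemma 3.4.** *There is a hyperbola $\gamma_0\in\mathcal H^\circ$ such that $h(\gamma_0)\ne0$ and $\dim_{\gamma_0}\mathcal H=2(a(\sigma)-r)$.*

*Proof*: The orbit map $\iota(z_1,z_2)=(z_1+z_2\mathbf j)\,x$ from $\mathbf C^2\smallsetminus\{0\}$ to $U$ is holomorphic and $\mathbf C^*$-equivariant, hence polynomial. Since $\zeta x=x$, we have $\iota(\zeta z_1,\zeta^{-1}z_2)=\iota(z_1,z_2)$. Therefore
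$$\gamma_0(s)=\iota(s^t,s^{-t})$$
is well defined and belongs to $\mathcal H^\circ$. The form $\iota^*\varphi$ has weight $2$, and it is nonzero because $\varphi(\xi,J\xi)\neq0$. So it equals $\kappa\,dz_1\wedge dz_2$ with $\kappa\in\mathbf C^*$. Then $\iota^*\theta=\kappa\,(z_1dz_2-z_2dz_1)$, and $h(\gamma_0)=-2t\kappa\ne0$.

Write $t=p/q$ and $s=w^q$. To $\gamma\in\mathcal H^\circ$ associate the maps $g_-=w^p\cdot\gamma(w^q)$ and $g_+=w^{-p}\cdot\gamma(w^q)$, which are regular at $0$ and $\infty$ respectively. They form a section of the fibration $\mathcal U\to\mathbf P^1$ with fibre $U$ defined by the gluing $g_-=w^{2p}\cdot g_+$. The group $\mu_q$ acts on the smooth variety $\mathcal U$ by $\eta\,(w,g_\pm)=(\eta w,\eta^{\mp p}g_\pm)$. In this way $\mathcal H^\circ$ is identified with the fixed locus of $\mu_q$ in the space of sections passing through $(0,\bar x)$ and $(\infty,x)$.

The curvature of a hyperkähler cone is annihilated by $\xi,I\xi,J\xi,K\xi$. Hence $\iota^*T_U$ is flat, and parallel transport identifies it holomorphically with the trivial bundle of fibre $T=T_xU$. Since $\nabla\xi=\mathrm{Id}$, the differential of $\lambda\in\mathbf C^*$ becomes multiplication by $\lambda$. The normal bundle of the section attached to $\gamma_0$ is therefore $T\otimes\mathcal O(2p)$. As $H^1(\mathbf P^1,\mathcal O(2p-2))=0$, the space of sections through the two points is smooth at $\gamma_0$. Its tangent vectors, written as variations of $\gamma_0(w^q)$, are the Laurent polynomials
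$$v(w)=\sum_{|l|<p}v_l\,w^l,\qquad v_l\in T .$$

The fixed locus of $\mu_q$ is then smooth at $\gamma_0$, and its tangent space consists of the invariant $v$. Parallel transport along the loop $\mathbf e(\tau)x$, $0\le\tau\le t$, is $\zeta^{-1}d\zeta=M$. So invariance means $Mv(\mathbf e(1/q)w)=v(w)$, that is $Mv_l=\mathbf e(-l/q)\,v_l$ for all $l$. The dimension of the space of solutions is the number of pairs $(j,l)$ with $l/q\equiv\beta_j$ and $|l/q|<t$. By Lemma 1.5 it is $2(a(\sigma)-r)$. ∎

The hypotheses of Proposition 3.2 are used in the next lemma.

**Lemma 3.5.** *Let $B$ be a smooth connected curve, and $b\mapsto\gamma_b$ a finite morphism from $B$ to $\mathcal H$ whose image meets $\mathcal H^\circ$. Then $h(\gamma_b)$ tends to $0$ at each point at infinity of $B$.*

*Proof*: Let $\varepsilon$ be a local parameter at such a point. For $\varepsilon\neq0$ small, $\gamma_\varepsilon$ lies in $\mathcal H^\circ$. Its coefficients $c_{il}(\varepsilon)$ are meromorphic, and at least one has a pole since the morphism is finite. For $\vartheta\in\mathbf R$ put
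$$\Phi(\vartheta)=\max_{i,l}\ \frac{l\vartheta-\operatorname{ord}c_{il}}{d_i}.$$
This function is convex and piecewise affine, with slopes in $[-t,t]$. The extreme coefficients are the coordinates of $x$ and $\bar x$, so $\Phi(\vartheta)=t|\vartheta|$ for $|\vartheta|$ large. On the other hand $\Phi(0)>0$. Hence $\Phi$ has at least one slope $\tau$ with $|\tau|<t$.

Take any such slope, and let $\Theta$ be the largest open interval on which $\Phi(\vartheta)=c+\tau\vartheta$. Replacing $\varepsilon$ by one of its roots, we may assume that $c$ is an integer. Put $g_\varepsilon(s)=\varepsilon^cs^{-\tau}\cdot\gamma_\varepsilon(s)$, so that
$$P_i(g_\varepsilon(s))=\sum_l c_{il}(\varepsilon)\,\varepsilon^{d_ic}\,s^{\,l-d_i\tau}.$$
On the circle $|s|=|\varepsilon|^{-\vartheta}$, each term has the size of a power of $|\varepsilon|$. The exponent is an affine function of $\vartheta$, nonnegative on $\Theta$, so it is either positive on $\Theta$ or identically zero. The second case occurs for at least one term, and it requires $l=d_i\tau$. It follows that, as $\varepsilon\to0$, $g_\varepsilon(s)$ tends to a point $y\in U$ independent of $s$, uniformly for $\vartheta$ in a compact subset of $\Theta$. This point is fixed by $\mathbf e(\tau)$.

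The loop $\chi\mapsto\mathbf e(\tau\chi)\,y$, $0\le\chi\le1$, is thus a uniform limit of rescaled images of circles under $\gamma_\varepsilon$. So it has class $[\sigma]$. If $\tau>0$ this contradicts the minimality of $t$. If $\tau<0$, apply $\mathbf j$, which is isotopic to the identity: we get the loop $\mathbf e(|\tau|\chi)\,\mathbf jy$, and the same contradiction. Therefore $\tau=0$. The class $[\sigma]$ is then trivial, so $t<1$; moreover
$$\Phi(\vartheta)=\max(c,\,t|\vartheta|),\qquad c>0,\qquad \Theta=\ ]-c/t,\ c/t[\ .$$

Since $t<1$ we can choose $\vartheta$ with $c<\vartheta<c/t$. Put $\delta=|\varepsilon|^\vartheta$. By the Darboux theorem there is a neighbourhood of $y$ on which $\theta=\sum_{j=1}^r X_j\,dY_j+d\psi$, with $X_j,Y_j,\psi$ holomorphic and bounded. For $\varepsilon$ small, $g_\varepsilon=\varepsilon^c\cdot\gamma_\varepsilon$ maps the annulus $\delta\le|s|\le\delta^{-1}$ into this neighbourhood. By Cauchy's inequalities, the Laurent coefficients $X_{j,l}$ and $Y_{j,l}$ of $X_j\circ g_\varepsilon$ and $Y_j\circ g_\varepsilon$ are bounded by $C\delta^{|l|}$, with $C$ independent of $\varepsilon$. Using (1) we obtain
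$$h(\gamma_\varepsilon)=\varepsilon^{-2c}\sum_j\sum_{l\ne0}l\,X_{j,-l}\,Y_{j,l}=O\big(|\varepsilon|^{2(\vartheta-c)}\big),$$
which tends to $0$. ∎

(3.6) We can now prove Proposition 3.2. Suppose $a(\sigma)>r$. By Lemma 3.4 there is a closed irreducible curve in $\mathcal H$ through $\gamma_0$; let $B$ be its normalization. The function $h$ is holomorphic on $B$, and tends to $0$ at infinity by Lemma 3.5. By the maximum principle it vanishes identically, contradicting $h(\gamma_0)\ne0$. ∎

(3.7) To deduce part a) of the Theorem, it remains to see that every conjugacy class is the class of some sector. Let $\tilde U$ be the universal covering of $U$, and $\tilde V$ the normalization of $V$ in $\tilde U$. The action of the simply connected group $\mathbf H^*$ lifts to $\tilde U$ and commutes with $\pi$.

The quotient $Z=\tilde U/\mathbf C^*$ is a projective orbifold. Since $\varphi^r$ has weight $2r$, its orbifold anticanonical bundle is $\mathcal O(2r)$, which is ample. By the Kodaira–Baily theorem $H^i(Z,\mathcal O_Z)=0$ for $i>0$. The same holds for a $\pi$-equivariant resolution of $Z$, because quotient singularities are rational. By the holomorphic Lefschetz formula, every $g\in\pi$ has a fixed point in $Z$. So $g\tilde x=\lambda\tilde x$ for some $\tilde x\in\tilde U$ and $\lambda\in\mathbf C^*$. As $g$ has finite order, $\lambda=\mathbf e(t)$ with $t$ rational and positive. The image of $\tilde x$ in $U$ lies in a sector of class $[g]$. Propositions 3.2 and 1.6 now give a).

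(3.8) We turn to b). A quotient singularity has no contact divisor of trivial class by (2.1). Conversely, suppose that there is no such divisor. By Proposition 3.2 no sector of trivial class has $t<1$, which means that $\mathbf C^*$ acts freely on $\tilde U$. Then $Z$ is a projective manifold of dimension $2r-1$, and $\tilde V$ is the cone over $Z$ attached to an ample line bundle $L$ with $K_Z\cong L^{-2r}$. By the Kobayashi–Ochiai theorem [KO], $(Z,L)$ is $(\mathbf P^{2r-1},\mathcal O(1))$. So $\tilde V=\mathbf C^{2r}$, and $V=\mathbf C^{2r}/\pi$. ∎

## 4. Finiteness

(4.1) Let $m$ be the largest order of a stabilizer of $\mathbf C^*$ on $U$. To prove c) we first bound $m$, by showing that many multiples of the shortest orbit again give contact divisors. We denote by $p_n$ the $n$-th prime.

**Proposition 4.2.** *We have $m<2\,p_{\nu+r}^2$.*

*Proof*: We may assume $m\ge2$. Let $x$ be a point with stabilizer of order $m$. For $\ell\ge1$, let $\sigma_\ell$ be the sector with $t=\ell/m$ which contains $x$. No sector has $t<1/m$, so $a(\sigma_1)=r$ by Proposition 3.2. By Lemma 1.5, the numbers $\beta_j$ attached to $\sigma_1$ satisfy $\|\beta_j\|\ge1/m$. Those attached to $\sigma_\ell$ are the $\ell\beta_j$, modulo $\mathbf Z$.

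Let $\ell$ be a prime with $a(\sigma_\ell)>r$. By Lemma 1.5 there are an index $j$ and an integer $l$ with
$$\Big|\beta_j-\frac l\ell\Big|<\frac1m .$$
The fraction $l/\ell$ is not an integer, because $\|\beta_j\|\ge1/m$. If another prime $\ell'$ satisfies such an inequality with the same $j$, then
$$\frac1{\ell\ell'}\le\Big|\frac l\ell-\frac{l'}{\ell'}\Big|<\frac2m ,$$
so $m<2\ell\ell'$. Up to sign and modulo $\mathbf Z$, the $\beta_j$ take at most $r$ values. Hence $a(\sigma_\ell)=r$ for all primes $\ell$ with $2\ell^2\le m$, with at most $r$ exceptions. If $m\ge2p_{\nu+r}^2$, these sectors together with $\sigma_1$ give at least $\nu+1$ contact divisors, which is absurd. ∎

(4.3) Next we bound the degrees of the generators of $R$. Put $Z=U/\mathbf C^*=\operatorname{Proj}R$, and let $\Delta$ be the branch divisor of this orbifold. The pair $(Z,\Delta)$ is klt, and $-(K_Z+\Delta)$ is ample as in (3.7). The order of every stabilizer divides $m!$, so $L=\mathcal O_Z(m!)$ is an ample line bundle.

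Kollár's effective base point freeness theorem [Ko] applies to a nef line bundle $L$ on a projective klt pair such that $L-(K_Z+\Delta)$ is ample. It gives an integer $e$, depending only on the dimension, such that $L^e$ is generated by its global sections. Put $D=e\cdot m!$. Then $R_D$ contains a system of parameters $Q_1,\dots,Q_{2r}$.

The ring $R$ is Gorenstein, and its canonical module is generated by $\varphi^r$, of degree $2r$. So $R/(Q_1,\dots,Q_{2r})$ vanishes in degrees $>2r(D-1)$, and $R$ is generated in degrees $\le2rD$. By Proposition 4.2 this number is bounded in terms of $r$ and $\nu$.

Now Namikawa's theorem [N2] states that there are only finitely many conical symplectic varieties of given dimension whose coordinate ring is generated in degrees below a given bound. This proves c). ∎

## 5. Complements

(5.1) Parts a) and b) show that a singular point always has a contact divisor. By taking slices we get a statement for arbitrary symplectic singularities. Recall that the components of the singular locus have even codimension [K2]. The following result refines Namikawa's theorem [N1] that a symplectic variety is terminal if and only if its singular locus has codimension $\ge4$.

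**Proposition 5.2.** *Let $V$ be a variety with symplectic singularities, and $Y$ an irreducible component of its singular locus, of codimension $2c$. The smallest discrepancy of a divisor with center $Y$ is $c-1$.*

*Proof*: By [K2], the Poisson structure of $V$ induces a symplectic structure on a dense open subset of $Y$. Shrinking $V$, we may assume that $Y$ is the whole singular locus, and that there is a morphism $y:V\to\mathbf C^{\dim Y}$, étale on $Y$, such that the matrix $(\{y_i,y_j\})$ is invertible on $V$. Let $f:X\to V$ be a resolution such that $f^{-1}(Y)$ is a divisor; we can arrange that it contains any given divisor with center $Y$.

Let $\mathrm o$ be a general point of $Y$, and $V'$ the fibre of $y$ through $\mathrm o$. By Bertini's theorem $V'$ is normal and $X'=f^{-1}(V')$ is a resolution of $V'$. Since the matrix of brackets is invertible, $\varphi$ restricts to a symplectic form on $V'\smallsetminus Y$, and this form extends to $X'$. So $(V',\mathrm o)$ is an isolated symplectic singularity of dimension $2c$. It is not smooth, because $V$ is singular at $\mathrm o$.

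The components of $f^{-1}(\mathrm o)$ are cut out on $X'$ by the divisors of $X$ with center $Y$, and by adjunction they have the same discrepancies. These are all $\ge c-1$ by Proposition 1.6. One of them equals $c-1$ by the Theorem and Corollary 1.8. ∎

(5.3) We return to an isolated singularity, with the grading of (1.3). Suppose that $\nu=1$ and that $R$ has no elements of odd degree. The sector $(1/2,U)$ has $a=r$, so Proposition 3.2 forces $m=2$. Then $U/\mathbf C^*$ is a Fano manifold, on which $\theta$ defines a contact structure. By the classification of these manifolds ([OA], [HLW]), $V$ is the closure of a minimal nilpotent orbit.

It remains to determine the singularities with $\nu=1$ for which $R$ has elements of odd degree. We also do not know whether $\nu$ can be bounded in terms of the topology of the link, or whether part c) has an analogue for non-isolated singularities.
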